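# Robust Gaussian mean and covariance estimation at the low-degree threshold in fixed polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one polynomial-time algorithm that, from $n$ samples of $N(\mu,\Sigma)$ in $\mathbb R^d$ with an $\varepsilon$-fraction of adversarial outliers, estimates $\Sigma$ to relative spectral error
$$O\Big(\varepsilon\log\tfrac1\varepsilon+\varepsilon^{1/2}(d^2/n)^{1/4}+\sqrt{(d+\log(1/\delta))/n}\Big)$$
with probability $1-\delta$, whenever this rate is below a small constant. It attains a corresponding rate for $\mu$ in Mahalanobis norm. Constant accuracy therefore needs only $O(d+\varepsilon^2d^2)$ samples. This bound was previously known only up to polylogarithmic factors and in quasi-polynomial time. The main tool is a degree-four certificate for sparse singular values that loses no logarithmic factor.

## 1. Introduction

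Let $x_1,\dots,x_n$ be independent samples from $N(\mu,\Sigma)$, where $\mu\in\mathbb R^d$ and $\Sigma\succ0$ are unknown. An adversary inspects them and replaces at most $\varepsilon n$ of them. We observe the resulting points $y_1,\dots,y_n$. Write $\|\cdot\|$ for the Euclidean or operator norm, and put
$$\operatorname{err}(\hat\mu)=\|\Sigma^{-1/2}(\hat\mu-\mu)\|,\qquad \operatorname{err}(\hat\Sigma)=\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|.$$
Define $\operatorname{err}_F(\hat\Sigma)$ in the same way with the Frobenius norm. Without computational constraints, the optimal rate for the first two errors is $\varepsilon+\sqrt{d/n}$ [CGR].

### Best previous results

**Many samples.** Diakonikolas et al. [DKK+] obtained error $\tilde O(\varepsilon)$ in polynomial time. Kothari, Manohar and Zhang [KMZ] showed that a degree-12 sum-of-squares relaxation achieves it with $\tilde O(d^2\log^5(1/\delta)/\varepsilon^2)$ samples. Building on their work, Hopkins, Kamath, Majid and Narayanan [HKMN] use $\tilde O((d^2+\log^2(1/\delta))/\varepsilon^2)$ samples.

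**Few samples.** The strongest result is due to Diakonikolas, Hopkins, Pensia and Tiegel [DHPT]; see [ABCS] for a recent account. For constant spectral error and constant confidence, the comparison is as follows.

| Result | Samples | Time |
|---|---|---|
| Fourth-moment methods [KSS] | at least of order $\varepsilon d^2$ | polynomial |
| [DHK], for $\varepsilon\ll d^{-1/2}$ | $\tilde O(d)$ | polynomial |
| [DHPT], any $\zeta>0$ | $\tilde O(d^{1+\zeta}+\varepsilon^2d^{2+2\zeta})$ | $n^{O(1/\zeta)}$ |
| [DHPT] | $\tilde O(d+\varepsilon^2d^2)$ | $n^{O(\log d)}$ |
| **This paper** | $O(d+\varepsilon^2d^2)$ | $n^{O(1)}$ |

**Lower bounds.** Low-degree lower bounds [MW, DHPT] indicate that $\tilde\Omega(\varepsilon^2d^2)$ samples are necessary for efficient algorithms. Statistical query lower bounds [DKS] indicate that errors $o(\varepsilon\sqrt{\log(1/\varepsilon)})$ for the mean and $o(\varepsilon\log(1/\varepsilon))$ for the covariance require superpolynomial time.

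### New results

For $\varepsilon,\delta\in(0,1/2)$, set $\rho=\sqrt{(d+\log(1/\delta))/n}$ and
$$\begin{aligned}
\alpha&=\varepsilon\log(1/\varepsilon)+\varepsilon^{1/2}(d^2/n)^{1/4}+\rho,\\
\beta&=\varepsilon\sqrt{\log(1/\varepsilon)}+\varepsilon^{3/4}(d^2/n)^{1/8}+\rho,\\
\gamma&=\varepsilon\log(1/\varepsilon)+\sqrt{(d^2+\log(1/\delta))/n}.
\end{aligned}$$

**Theorem 1.** *There are absolute constants $c,C>0$ and a deterministic $n^{O(1)}$-time algorithm with the following property. Given $y_1,\dots,y_n$, $\varepsilon$ and $\delta$ with $\alpha\le c$, it returns $\hat\mu,\hat\Sigma$ such that, with probability at least $1-\delta$,*
$$\operatorname{err}(\hat\Sigma)\le C\alpha,\qquad \operatorname{err}(\hat\mu)\le C\beta .$$
*If also $\gamma\le c$, then on the same event $\operatorname{err}_F(\hat\Sigma)\le C\gamma$ and $d_{TV}(N(\hat\mu,\hat\Sigma),N(\mu,\Sigma))\le C\gamma$.*

We count operations in exact real arithmetic, including symmetric eigendecompositions. Semidefinite programs are only solved approximately. The operation count does not depend on $\Sigma$.

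Theorem 1 has three direct consequences.

1. For $C'\varepsilon\log(1/\varepsilon)\le a\le c'$, with absolute constants $C',c'$, spectral error $a$ is achieved with
$$n=O\Big(\frac{\varepsilon^2d^2}{a^4}+\frac{d+\log(1/\delta)}{a^2}\Big).$$
2. With $L=\log(1/\varepsilon)$, the conclusions of [KMZ, Theorem 1] hold with the explicit errors $O(\varepsilon\sqrt L)$ and $O(\varepsilon L)$ using
$$n=O\Big(\frac{d^2}{\varepsilon^2L^4}+\frac{d+\log(1/\delta)}{\varepsilon^2L}\Big).$$
3. Total variation error $a\ge C'\varepsilon L$ is achieved with $O((d^2+\log(1/\delta))/a^2)$ samples, as in the problem without outliers.

For $n\gg d^2$, the gain is the removal of logarithmic factors and the optimal dependence on $\delta$. The larger gain is for $n\ll d^2$. It comes from a new certificate.

For $X\in\mathbb R^{n\times d}$ with rows $x_i$, define the sparse singular value
$$\sigma_k(X)=\max_{|T|\le k}\Big\|\sum_{i\in T}x_ix_i^\top\Big\|^{1/2}.$$
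Let $\mathcal Z_k$ be the set of positive semidefinite block matrices $Z=(Z_{ij})_{0\le i,j\le n}$, with $d\times d$ blocks, such that
$$Z_{ij}=Z_{ij}^\top,\qquad Z_{0i}=Z_{ii},\qquad \operatorname{tr}Z_{00}\le1,\qquad \sum_{i=1}^n\operatorname{tr}Z_{ii}\le k .$$
Define the semidefinite program
$$Q_k(X)=\max_{Z\in\mathcal Z_k}\sum_{i=1}^nx_i^\top Z_{ii}x_i .$$
Take $Z_{ij}=\omega_i\omega_jvv^\top$, where $\omega_0=1$, $\omega_i=1_{i\in T}$ and $\|v\|=1$. This shows that $Q_k(X)\ge\sigma_k(X)^2$ for every $X$. The relaxation uses only moments of degree at most four in $(\omega,v)$.

**Theorem 2.** *Let $G$ be an $n\times d$ standard Gaussian matrix, with $d\le n$ and $1\le k\le n$. Put $\bar d=\max(d,\lceil\sqrt n\rceil)$. With probability at least $1-e^{-t}$,*
$$Q_k(G)\le C\Big(\sqrt{n\bar d}+\sqrt{k\bar d\sqrt n}+t\Big).$$

The second term appears in [DHPT] with additional factors $d^{O(\zeta)}\operatorname{polylog}n$, at sum-of-squares degree $O(1/\zeta)$.

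Section 7 gives a low-degree lower bound that matches the middle terms of both $\alpha$ and $\beta$.

### Ideas and credit

We prove Theorem 2 with one Cauchy–Schwarz step followed by a partial transpose. This device comes from random tensor certificates [BM, GM, HSS]. Large inner products would cost a logarithm, so we first split them off by soft thresholding, in the spirit of [DM]. We bound the remaining matrix with creation and annihilation operators, a technique used for matrix norms in [BKM, BKNPW].

The filtering framework is from [DKK+, DK], and the iterative re-whitening is as in [CDGW, DK]. Our algorithm is different from the relaxation analyzed in [KMZ].

## 2. Preliminaries

The symbols $\lesssim$, $C$ and $c$ refer to absolute constants. The matrices $G,G',H,H'$ are independent $n\times d$ standard Gaussian matrices with rows $g_i,g'_i,h_i,h'_i$. A bar denotes the average of a list of vectors. By convexity, for integer $k$,
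$$\Big\|\sum_iq_ix_ix_i^\top\Big\|\le\sigma_k(X)^2\quad\text{if } q\in[0,1]^n\text{ and }\sum_iq_i\le k. \tag{1}$$

We use the following standard facts; see [V].

**(F1)** For $1\le m\le n$, with probability at least $1-e^{-t}$ we have $\sigma_m(G)^2\lesssim d+m\log(en/m)+t$. This is the Gaussian norm bound plus a union bound over subsets. Hence $\mathbb E\sigma_m(G)^2\lesssim d+m\log(en/m)$.

**(F2)** If $t\ge1$ and $n\ge d+t$, then with probability at least $1-e^{-t}$ we have $\|G^\top G/n-I\|+\|\bar g\|\lesssim\sqrt{(d+t)/n}$.

**(F3)** A function of $G$ that is 1-Lipschitz in Frobenius norm exceeds its mean by $\sqrt{2t}$ with probability at most $e^{-t}$. If a closed set has Gaussian measure at least $1/2$, then $G$ is within Frobenius distance $\sqrt{2t}$ of it with probability at least $1-e^{-t}$.

**(F4)** A centered 1-Lipschitz function of a uniform point on the unit sphere of $\mathbb R^d$ has subgaussian norm $O(d^{-1/2})$. If an $n\times n$ matrix has independent centered rows whose unit-direction marginals have subgaussian norm at most $K$, its expected norm is $O(K\sqrt n)$.

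We also use Gaussian decoupling. For a compact family of bilinear forms $B$ and independent standard Gaussian vectors $g,g'$,
$$\mathbb E\max_B B(g,g)\le\max_B\mathbb EB(g,g)+2\,\mathbb E\max_BB(g,g'). \tag{2}$$
To see this, note that Jensen's inequality bounds $\mathbb E\max_B[B(g,g)-\mathbb EB(g,g)]$ by $\mathbb E\max_B[B(g,g)-B(g',g')]$. The last bracket equals $B(u,v)+B(v,u)$, where $u,v=(g\pm g')/\sqrt2$ are independent standard Gaussian vectors.

## 3. The certificate

### 3.1 A matrix norm bound

**Lemma 3.** *Let $F\in\mathbb R^{n\times n}$ be deterministic. Suppose $|F_{ij}|\le\tau$ and every row and column of $F$ has norm at most $r$. Define the $nd\times nd$ matrix*
$$M_{(i,a),(j,b)}=F_{ij}H'_{ja}H_{ib}.$$
*With $p=\lceil\log(end)\rceil$,*
$$\mathbb E\|M\|\lesssim\|F\|+\sqrt{d+p}\;r+(d+p)\tau .$$

*Proof.* We work with polynomials in the entries of $H,H'$, under the Gaussian $L^2$ norm. The squared norm of a family of polynomials is the sum of their squared norms.

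Let $\partial_{ib}=\partial/\partial H_{ib}$ and $\partial'_{ja}=\partial/\partial H'_{ja}$. By Gaussian integration by parts, multiplication by $H_{ib}$ equals $\partial_{ib}+\partial_{ib}^*$, and $\partial_{ib}\partial_{ib}^*-\partial^*_{ib}\partial_{ib}=1$. The same holds for $H'$. Operators belonging to different entries commute.

*Basic inequalities.* Let $(\partial_{xy})$ be the derivatives for any one of the arrays $H,H',H^\top,H'^\top$. Put $N_x=\sum_y\partial_{xy}^*\partial_{xy}$. This operator multiplies a Hermite basis element by its degree in row $x$. The commutation relations and AM–GM give
$$\Big\|\sum_y\partial^*_{xy}\psi_y\Big\|^2=\sum_y\|\psi_y\|^2+\sum_{y,y'}\langle\partial_{xy'}\psi_y,\partial_{xy}\psi_{y'}\rangle\le\sum_y\|(1+N_x)^{1/2}\psi_y\|^2. \tag{3}$$
On polynomials of degree at most $p$ in the array, $\sum_xN_x\preceq p$. For such polynomials and any real vector $c$, it follows that
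$$\sum_xc_x^2\Big\|\sum_y\partial_{xy}^*\psi_y\Big\|^2\le(\|c\|^2+p\|c\|_\infty^2)\sum_y\|\psi_y\|^2. \tag{4}$$
By duality,
$$\sum_y\Big\|\sum_xc_x\partial_{xy}\phi_x\Big\|^2\le(\|c\|^2+p\|c\|_\infty^2)\sum_x\|\phi_x\|^2. \tag{5}$$

*Four terms.* Let $\psi=(\psi_{jb})$ have degree at most $p$ in each of $H$ and $H'$. Expand
$$H'_{ja}H_{ib}=(\partial'_{ja}+\partial'^*_{ja})(\partial_{ib}+\partial_{ib}^*).$$
This writes $M\psi$ as $T_1\psi+\dots+T_4\psi$.

First,
$$(T_1\psi)_{ia}=\sum_j\partial'^*_{ja}\Big(F_{ij}\sum_b\partial_{ib}^*\psi_{jb}\Big).$$
For each $i$, apply (4) to the outer sum with $(x,y)=(a,j)$ and $c\equiv1$. Then, for each $j$, apply (4) to the inner sum with $(x,y)=(i,b)$ and $c_i=F_{ij}$. We get $\|T_1\psi\|^2\le(d+p)(r^2+p\tau^2)\|\psi\|^2$.

Second,
$$(T_2\psi)_{ia}=\sum_j\partial'^*_{ja}\Big(F_{ij}\sum_b\partial_{ib}\psi_{jb}\Big).$$
Treat the outer sum as before and use $|F_{ij}|\le\tau$. Apply (5) to the inner sum with $(x,y)=(b,i)$ and $c\equiv1$. We get $\|T_2\psi\|\le(d+p)\tau\|\psi\|$.

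Third,
$$(T_3\psi)_{ia}=\sum_jF_{ij}\partial'_{ja}\Big(\sum_b\partial_{ib}\psi_{jb}\Big).$$
Apply (5) to the outer sum with $(x,y)=(j,a)$ and $c_j=F_{ij}$. Treat the inner sum as for $T_2$. We get $\|T_3\psi\|^2\le(r^2+p\tau^2)(d+p)\|\psi\|^2$.

Fourth,
$$(T_4\psi)_{ia}=\sum_b\partial_{ib}^*\sum_jF_{ij}\partial'_{ja}\psi_{jb}.$$
Let $N_i$ and $N'_j$ be the row-degree operators of $H$ and $H'$. Put $\chi_{jab}=(1+N'_j)^{-1/2}\partial'_{ja}\psi_{jb}$. If $N'_j\phi=\ell\phi$ with $\ell\ge1$, then each $\partial'_{ja}\phi$ lies in the $(\ell-1)$-eigenspace of $N'_j$, and $\sum_a\|\partial'_{ja}\phi\|^2=\ell\|\phi\|^2$. Hence $\|\chi\|\le\|\psi\|$. By (3),
$$\|T_4\psi\|^2\le\sum_{a,b,i}\Big\|\sum_j(1+N_i)^{1/2}F_{ij}(1+N'_j)^{1/2}\chi_{jab}\Big\|^2 .$$
All the $N_i,N'_j$ are diagonal in the Hermite basis. On the coefficients of one basis element, the operator above acts as an $n\times n$ matrix $(I+\Delta)F(I+\Delta')$ with $\Delta,\Delta'$ diagonal. The row degrees sum to at most $p$, and $\sqrt{1+x}-1\le\sqrt x$. So $\|\Delta\|_F,\|\Delta'\|_F\le\sqrt p$. Bounding $\Delta F$, $F\Delta'$ and $\Delta F\Delta'$ in Frobenius norm gives
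$$\|T_4\psi\|\le(\|F\|+2\sqrt p\,r+p\tau)\|\psi\|.$$

*Conclusion.* We have shown $\|M\psi\|\le\Lambda\|\psi\|$, where $\Lambda=C(\|F\|+\sqrt{d+p}\,r+(d+p)\tau)$. The same bound holds for $M^\top$, which has the same form with $F$ transposed and $H,H'$ exchanged.

The quantity $\operatorname{tr}(M^\top M)^p$ is the squared Frobenius norm of an alternating product of $p$ factors $M,M^\top$. Apply this product to each of the $nd$ constant coordinate vectors. Each factor raises the degree in each array by one, so the bound applies at every step. Therefore $\mathbb E\|M\|^{2p}\le nd\,\Lambda^{2p}$, and $(nd)^{1/(2p)}\le\sqrt e$. ∎

### 3.2 Splitting off large inner products

**Lemma 4.** *Let $d\le n\le d^2$. There is a decomposition $GG'^\top=F+S$, depending only on $G,G'$, such that*
$$\mathbb E\|S\|\lesssim\sqrt{nd},\qquad \mathbb E\max_{i,j}|F_{ij}|\lesssim\sqrt n,\qquad \mathbb E\|F\|\lesssim n,\qquad \mathbb E\,r(F)\lesssim\sqrt{nd}.$$
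*Here $r(F)$ is the largest row or column norm of $F$.*

*Proof.* Put
$$m=\lceil d^2/n\rceil,\qquad \sigma=\sigma_m(G'),\qquad\lambda=\max_i\|g_i\|,\qquad\tau=\sigma\lambda/\sqrt m .$$
We have $m\log(en/m)\le(2d^2/n)\log(en^2/d^2)\lesssim d$ and $\log n\lesssim d$. By (F1), $\mathbb E\sigma^2\lesssim d$ and $\mathbb E\lambda^2\lesssim d$. Hence $\mathbb E\tau\lesssim\sqrt n$.

Let $\varphi(x)=\operatorname{sign}(x)(|x|-\tau)_+$. Define $S_{ij}=\varphi(\langle g_i,g'_j\rangle)$ and $F=GG'^\top-S$. Then $|F_{ij}|\le\min(\tau,|\langle g_i,g_j'\rangle|)$. The rows of $GG'^\top$ have norm at most $\lambda\|G'\|$, and the columns satisfy the symmetric bound. This proves the second and fourth claims.

Now condition on $G'$ and on the lengths $\|g_i\|$. This fixes $\tau$ and leaves the $g_i$ independent and uniform on spheres of radius at most $\lambda$.

If $\|x\|\le\lambda$, then fewer than $m$ indices $j$ satisfy $|\langle x,g_j'\rangle|>\tau$. Otherwise $m$ such indices would give $m\tau^2<\sigma^2\lambda^2$. For a unit vector $b$, consider
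$$x\mapsto\sum_jb_j\varphi(\langle x,g'_j\rangle).$$
This function is odd, continuous and piecewise linear. On the ball of radius $\lambda$, its gradient is a sum of fewer than $m$ of the vectors $b_jg'_j$. It is therefore $\sigma$-Lipschitz on that ball.

By (F4), the rows of $S$ are conditionally independent and centered, with subgaussian norm $O(\sigma\lambda/\sqrt d)$. Thus $\mathbb E\|S\|\lesssim\sqrt{n/d}\;\mathbb E[\sigma\lambda]\lesssim\sqrt{nd}$. The third claim follows from $\|F\|\le\|G\|\|G'\|+\|S\|$. ∎

### 3.3 Proof of Theorem 2

Appending columns to $G$ cannot decrease $Q_k$, because the blocks of $Z$ can be padded with zeros. So we may replace $d$ by $\bar d$ and assume $d\le n\le d^2$. Let $q=\mathbb EQ_k(G)$. Sums over $i,j$ run from $1$ to $n$.

*Step 1: Cauchy–Schwarz.* By (2),
$$q\le k+2\,\mathbb E\max_Z\sum_ig_i^\top Z_{ii}h_i.$$
Write $Z_{ij}=R_iR_j^\top$, so that $\|R_0\|_F\le1$. Let $K_Z$ be the $n\times n$ matrix with entries $h_i^\top Z_{ij}h_j$. It is positive semidefinite, and $\operatorname{tr}K_Z\le Q_k(H)$. Since $Z_{ii}=Z_{0i}$,
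$$\sum_ig_i^\top Z_{ii}h_i=\Big\langle R_0,\sum_ig_ih_i^\top R_i\Big\rangle\le\Big\|\sum_ig_ih_i^\top R_i\Big\|_F=\langle GG^\top,K_Z\rangle^{1/2}.$$
Hence
$$q\le k+2\sqrt W,\qquad\text{where } W=\mathbb E\max_Z\langle GG^\top,K_Z\rangle. \tag{6}$$

*Step 2: splitting.* Apply (2) in $G$ with $H$ fixed, and then use Lemma 4. We have $\langle S,K_Z\rangle\le\|S\|Q_k(H)$, and $S$ is independent of $H$. Therefore
$$W\le dq+2\,\mathbb E\max_Z\langle GG'^\top,K_Z\rangle\le C\sqrt{nd}\;q+2\,\mathbb E\max_Z\langle F,K_Z\rangle. \tag{7}$$

*Step 3: partial transpose.* Apply (2) in $H$ with $F$ fixed:
$$\mathbb E\max_Z\langle F,K_Z\rangle\le k\,\mathbb E\max_i|F_{ii}|+2\,\mathbb E\max_Z\sum_{i,j}F_{ij}h_i^\top Z_{ij}h'_j .$$
Each block $Z_{ij}$ is symmetric, so $h_i^\top Z_{ij}h_j'=\langle Z_{ij},h'_jh_i^\top\rangle$. The last sum is thus the inner product of $(Z_{ij})_{i,j\ge1}$ with the matrix $M$ of Lemma 3. Since $(Z_{ij})_{i,j\ge1}$ is positive semidefinite with trace at most $k$, the sum is at most $k\|M\|$.

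Here $p\lesssim d$, so Lemmas 3 and 4 give
$$\mathbb E\|M\|\lesssim n+\sqrt d\sqrt{nd}+d\sqrt n\lesssim d\sqrt n.$$
By (7), $W\lesssim\sqrt{nd}\,q+kd\sqrt n$. Substitute this in (6) and use $k\le d\sqrt n$ to get
$$q\lesssim\sqrt{nd}+\sqrt{kd\sqrt n}.$$

*Step 4: concentration.* Testing $Z$ on the vector with $v$ in block $0$ and $-v$ in block $i$ shows that $Z_{ii}\preceq Z_{00}\preceq I$. So $\sqrt{Q_k}$ is a maximum of seminorms, each bounded by the Frobenius norm, and is 1-Lipschitz. By (F3), $Q_k(G)\le2q+4t$ with probability at least $1-e^{-t}$. ∎

## 4. Two filters

This section is deterministic. Let $B$ be the set of corrupted indices, with $|B|\le k$.

A filter starts from weights $w_i=1$. Given scores $s_i\ge0$, it performs the update
$$w_i\leftarrow w_i(1-s_i/s_{\max}),\qquad s_{\max}=\max_{i:w_i>0}s_i .$$
Call the scores *valid* if $\sum_{i\notin B}w_is_i<\sum_{i\in B}w_is_i$. Valid updates remove more weight from $B$ than from its complement. Each update also zeroes a new weight. So a sequence of valid updates has length at most $2k$, and throughout it the numbers
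$$q_i=1-w_i1_{i\notin B}\quad\text{satisfy}\quad q_i\in[0,1],\quad\sum_iq_i\le2k. \tag{8}$$

### 4.1 Covariance

**Lemma 5.** *Suppose $y_i=\Sigma^{1/2}g_i$ for all but $k$ indices. Suppose $1/n\le a\le1/35$, $\|G^\top G/n-I\|\le a$ and $Q_{2k}(G)\le an$. Given $y,k,a$, one can compute in polynomial time a matrix $\hat\Sigma$ with $\operatorname{err}(\hat\Sigma)\le7a$.*

*Proof.* Repeat the following steps.

1. Set $\Sigma_w=\frac1n\sum_iw_iy_iy_i^\top$ and $u_i=\Sigma_w^{-1/2}y_i$.
2. Find $Z\in\mathcal Z_{2k}$ maximizing $\sum_iw_iu_i^\top Z_{ii}u_i$ to additive error $1$. Set $s_i=u_i^\top Z_{ii}u_i$.
3. If $\sum_iw_is_i\le4an$, return $\Sigma_w$. Otherwise update the weights.

By (1) and (8),
$$(1-2a)\Sigma\preceq\frac1n\sum_{i\notin B}w_iy_iy_i^\top\preceq(1+a)\Sigma. \tag{9}$$
So $A=\Sigma_w^{-1/2}\Sigma^{1/2}$ exists and $\|A\|^2\le2$. The blocks $A^\top Z_{ij}A/2$ form an element of $\mathcal Z_{2k}$. Hence
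$$\sum_{i\notin B}w_is_i\le2Q_{2k}(G)\le2an,$$
and every update is valid.

At termination the optimum in step 2 is at most $5an$. Since $Q_{2k}\ge\sigma_{2k}^2$, this gives $\frac1n\sum_{i\in B}w_iy_iy_i^\top\preceq5a\Sigma_w$. Together with (9),
$$(1-2a)\Sigma\preceq\Sigma_w\preceq\frac{1+a}{1-5a}\Sigma\preceq(1+7a)\Sigma.$$

Step 2 takes polynomial time by the ellipsoid method. Its coefficients are polynomially bounded because $\sum_iw_iu_iu_i^\top=nI$, and feasible matrices have trace at most $2k+1$. Within the subspace given by the equality constraints, the feasible set contains a ball of inverse-polynomial radius around $\frac1{2d}\mathbb E[\omega\omega^\top]\otimes I$. Here $\omega_0=1$ and the other $\omega_i$ are independent Bernoulli$(1/(2n))$ variables. ∎

### 4.2 Means

Call $z_1,\dots,z_n\in\mathbb R^m$ *$(k,\theta)$-stable* if $k/n\le\theta$ and
$$\Big\|\frac1n\sum_iz_iz_i^\top-I\Big\|\le\theta,\qquad\|\bar z\|^2\le\theta,\qquad\sigma_{2k}(z)^2\le\theta n .$$
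Directly from the definition, for a square matrix $A$,
$$z\text{ is }(k,\theta)\text{-stable and }\|AA^\top-I\|\le b\le1\ \Longrightarrow\ (Az_i)\text{ is }(k,2\theta+b)\text{-stable}. \tag{10}$$

The next lemma is the standard stability-based filter [DK]. We prove it in the form we need.

**Lemma 6.** *There is an absolute $c_0>0$ with the following property. Suppose $z$ is $(k,\theta)$-stable with $\theta\le c_0$, and $y_i=\nu+z_i$ for all but $k$ indices. Given $y,k,\theta$, one can compute in polynomial time a vector $\hat\nu$ with $\|\hat\nu-\nu-\bar z\|\lesssim\sqrt{\theta k/n}$.*

*Proof.* Put $\eta=k/n$. For the current weights, let
$$\mu_w=\frac{\sum_iw_iy_i}{\sum_iw_i},\qquad C_w=\frac1n\sum_iw_i(y_i-\mu_w)(y_i-\mu_w)^\top,\qquad\lambda=(\|C_w\|-1)_+ .$$
If $\lambda\le K\theta$, for a large constant $K$, return $\mu_w$. Otherwise let $v$ be a top unit eigenvector of $C_w$. Let $T$ consist of the $k$ indices with the largest values of $w_i\langle y_i-\mu_w,v\rangle^2$. Update with the scores $s_i=\langle y_i-\mu_w,v\rangle^21_{i\in T}$.

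For the analysis, translate so that $\nu=0$. With $q$ as in (8), put
$$\pi=\frac1n\sum_i(1-q_i)\ge1-2\eta,\qquad m_q=\frac1n\sum_i(1-q_i)z_i.$$
Cauchy–Schwarz and (1) give $\|m_q-\bar z\|\le\sqrt{2\eta\theta}$, so $\|m_q\|\le2\sqrt\theta$. For a unit vector $u$, the uncorrupted part of $u^\top C_wu$ is
$$\frac1n\sum_i(1-q_i)\langle z_i,u\rangle^2-2\langle m_q,u\rangle\langle\mu_w,u\rangle+\pi\langle\mu_w,u\rangle^2.$$
It lies between $1-10\theta$ and $1+3\theta+3\|\mu_w\|^2$. So the corrupted part is at most $\lambda+10\theta$ in every direction.

Since $\sum_iw_i(y_i-\mu_w)=0$, Cauchy–Schwarz over $B$ gives $\|m_q-\pi\mu_w\|\le\sqrt{\eta(\lambda+10\theta)}$. Therefore
$$\|\mu_w-\bar z\|\lesssim\sqrt{\eta(\lambda+\theta)},\qquad\|\mu_w\|^2\lesssim\theta+\eta\lambda.$$
This proves the error bound at termination.

Now suppose $\lambda>K\theta$, with $K$ large and $c_0$ small. The corrupted part of $v^\top C_wv$ is at least $\lambda-C(\theta+\eta\lambda)\ge\lambda/2$. By the choice of $T$, we get $\frac1n\sum_iw_is_i\ge\lambda/2$. Uncorrupted indices contribute at most $2\theta+2\eta\|\mu_w\|^2<\lambda/4$ to this sum. So the update is valid. ∎

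## 5. Stability of the squared sample

For $n\gg d^2$ we apply Lemma 6 to the matrices $z(g)=(gg^\top-I)/\sqrt2$. We regard them as vectors in the space of symmetric matrices with the Frobenius inner product, which has dimension $m=d(d+1)/2$. For standard Gaussian $g$, the vector $z(g)$ is centered and isotropic. By Bernstein's inequality,
$$\Pr(|\langle z(g),P\rangle|>s)\le p_s:=\min(1,2e^{-cs})\qquad\text{if }\|P\|_F=1. \tag{11}$$

We use two published results.

**(F5)** [T, Corollary 2]. Let $z_1,\dots,z_n\in\mathbb R^m$ be i.i.d., centered and isotropic, with $n\ge2m$. Suppose the eighth moments of their unit-direction marginals are $O(1)$. Then with probability at least $1-1/m$,
$$\Big\|\frac1n\sum_iz_iz_i^\top-I\Big\|\lesssim\frac1n\max_i\|z_i\|^2+\sqrt{m/n}.$$

**(F6)** The local VC inequality (see [BLM, Theorem 13.7]). Suppose a countable class of sets has VC dimension at most $V$, and each set has probability at most $p$. With $\Pr_n$ the empirical measure and $y=V\log(e/p)/n$,
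$$\mathbb E\sup_A|{\Pr}_n(A)-\Pr(A)|\lesssim\sqrt{py}+y .$$
The lower deviation $\sup_A(\Pr(A)-\Pr_n(A))_+$ is also at most $p$. Since $\min(p,y)\le\sqrt{py}$, its expectation is $O(\sqrt{py})$.

**Lemma 7.** *Let $n\ge2d^2$ and $1\le t\le k\le n/10$. Put $\eta=k/n$ and $L=\log(1/\eta)$. With probability at least $1-e^{-t}$, there is a matrix $\tilde G$, differing from $G$ in at most $2t$ rows, such that:*

1. *$(z(\tilde g_i))$ is $(k,\theta)$-stable with $\theta=C(\eta L^2+d/\sqrt n+L\sqrt{t/n})$.*
2. *$\tilde V=\tilde G^\top\tilde G/n$ satisfies $\|\tilde V-I\|\lesssim\sqrt{(d+t)/n}$ and $\|\tilde V-I\|_F\lesssim\sqrt{(d^2+t)/n}$.*

*Proof.* *Step 1: an event of constant probability.* Write $z_i=z(g_i)$ and $V=G^\top G/n$. We claim that with probability at least $1/2$ all of the following hold:
$$\Big\|\frac1n\sum_iz_iz_i^\top-I\Big\|\lesssim\frac d{\sqrt n},\qquad\frac{\sigma_{2k}(z)^2}n\lesssim\eta L^2+\frac d{\sqrt n}, \tag{12}$$
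$$\|V-I\|\lesssim\sqrt{d/n},\qquad\|V-I\|_F\lesssim d/\sqrt n,\qquad\sigma_{\lceil2t\rceil}(G)^2\lesssim d+t\log(en/t). \tag{13}$$

With large enough constants, (13) holds with probability at least $0.9$. This follows from (F1), (F2) and $\mathbb E\|V-I\|_F^2=d(d+1)/n$.

With probability at least $0.9$ we have $\max_i\|z_i\|_F^2\lesssim d^2+\log^2n$. So for $d\ge4$, (F5) gives the first bound in (12) with probability at least $0.8$. For $d\le3$, Chebyshev's inequality gives the same conclusion.

For the second bound, let $\Delta_s$ be the lower deviation of the class of sets $\{z:|\langle z,P\rangle|>s\}$, with $P$ in a countable dense subset of the unit sphere. These sets are unions of two halfspaces, so the class has VC dimension $O(m)$. Put $\Delta=\int_0^\infty2s\Delta_s\,ds$. By (11) and (F6), $\mathbb E\Delta\lesssim\sqrt{m/n}$. So $\Delta\lesssim d/\sqrt n$ with probability at least $0.9$.

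Choose $\ell=O(L)$ with $\int_\ell^\infty2sp_s\,ds\le\eta$. For $|T|\le2k$,
$$\frac1n\sum_{i\notin T}\langle z_i,P\rangle^2\ge\int_0^\ell2s\big(\Pr(|\langle z,P\rangle|>s)-\Delta_s-2\eta\big)\,ds\ge1-\eta-\Delta-2\eta\ell^2 .$$
By continuity the resulting bound holds for every unit $P$. Subtracting it from the upper bound on $\frac1n\sum_i\langle z_i,P\rangle^2$ gives the second bound in (12). This proves the claim.

*Step 2: high probability.* Conditions (12) and (13) define a closed set. By (F3), with probability at least $1-e^{-t}$ we can write $G=G^0+E$, where $G^0$ satisfies them and $\|E\|_F^2\le2t$.

Replace every row of $E$ of norm greater than $1$ by zero. At most $2t$ rows change. Call the result $\tilde E$, with rows $e_i$, and set $\tilde G=G^0+\tilde E$. Then
$$\|\tilde G^\top\tilde G-G^{0\top}G^0\|_F\le2\|G^0\|\sqrt{2t}+2t\lesssim\sqrt{nt}.$$
This proves item 2. It also gives the condition on the mean in item 1, since that mean is $(\tilde V-I)/\sqrt2$.

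For symmetric $P$ with $\|P\|_F=1$,
$$\sqrt2\,\langle z(\tilde g_i)-z(g_i^0),P\rangle=2e_i^\top Pg_i^0+e_i^\top Pe_i .$$
The numbers $\|e_i\|^2$ lie in $[0,1]$ and sum to at most $2t$. So (1) and (13) give
$$\sum_i\langle z(\tilde g_i)-z(g_i^0),P\rangle^2\le4\operatorname{tr}\Big(P^2\sum_i\|e_i\|^2g_i^0g_i^{0\top}\Big)+2t\lesssim d+t\log(en/t).$$
Moreover,
$$t\log(en/t)=t(1+2L)+t\log(\eta^2n/t)\le t(1+2L)+\eta^2n.$$
The preceding sum is therefore $O(\kappa^2n)$, where $\kappa=\sqrt{d/n}+\eta+\sqrt{Lt/n}=O(1)$.

By the triangle inequality in $\ell_2^n$, passing from $G^0$ to $\tilde G$ changes the first quantity in (12) by $O(\kappa)$. The second quantity is at most doubled, plus $O(\kappa^2)$. This proves item 1. ∎

## 6. Proof of Theorem 1

Put $t=\log(10/\delta)$ and $k=\lceil\varepsilon n\rceil$. Replacing $\varepsilon$ by $k/n\le\varepsilon+1/n$ changes $\alpha,\beta,\gamma$ only by constant factors, so assume $\varepsilon=k/n$. We use at most five events, each failing with probability at most $e^{-t}$. Outside these events the algorithm may abort.

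### Covariance

The points $(y_{2i-1}-y_{2i})/\sqrt2$ are $\lfloor n/2\rfloor$ samples from $N(0,\Sigma)$, of which at most $k$ are corrupted. This reduction also changes the rates only by constants. So in this part assume $y_i=\Sigma^{1/2}g_i$ for all but $k$ indices. Let $C_0$ be a large absolute constant. We choose $c$ after $C_0$.

**Case $n\le C_0d^2$.** Here $\bar d\lesssim d$, so Theorem 2 gives
$$Q_{2k}(G)/n\lesssim\sqrt{d/n}+\varepsilon^{1/2}(d^2/n)^{1/4}+t/n\lesssim\alpha .$$
By (F2), Lemma 5 applies with $a=C\alpha$. It returns $\hat\Sigma$ with $\operatorname{err}(\hat\Sigma)\lesssim\alpha$.

**Case $n>C_0d^2$.** Now Theorem 2 gives $Q_{2k}(G)/n\lesssim n^{-1/4}+\sqrt\varepsilon+t/n\lesssim\sqrt\alpha$. Lemma 5 yields an initial estimate with error $O(\sqrt\alpha)$, which we refine.

Apply Lemma 7 with $k'=k+\lceil2t\rceil$ in place of $k$, so that $\eta=k'/n$. Then $y_i=\Sigma^{1/2}\tilde g_i$ for all but $k'$ indices. For large $C_0$ and small $c$, we have $\theta\le c_0/4$.

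The function $x\log(1/x)$ is increasing and subadditive for small $x$, and $\eta\le\varepsilon+3t/n$. Hence $\eta L\lesssim\varepsilon\log(1/\varepsilon)+\sqrt{t/n}$. It follows that
$$\sqrt{\eta\theta}\lesssim\eta L+\sqrt{\eta d/\sqrt n}+\sqrt{\eta L\sqrt{t/n}}\lesssim\alpha. \tag{14}$$

Suppose the current estimate has $\operatorname{err}(\hat\Sigma)\le a\le\min(c_0/6,1/10)$. Put $A=\hat\Sigma^{-1/2}\Sigma^{1/2}$, and compute
$$Y_i=\hat\Sigma^{-1/2}y_iy_i^\top\hat\Sigma^{-1/2}/\sqrt2.$$
For all but $k'$ indices,
$$Y_i=AA^\top/\sqrt2+A\,z(\tilde g_i)A^\top.$$
The linear map $P\mapsto APA^\top$ has singular values in $[(1+a)^{-1},(1-a)^{-1}]$. By (10), the points $Az(\tilde g_i)A^\top$ are $(k',2\theta+3a)$-stable. Lemma 6 returns a symmetric matrix $\hat\nu$ with
$$\|\sqrt2\,\hat\nu-A\tilde VA^\top\|_F\lesssim\sqrt{\eta(\theta+a)}.$$

Set $\hat\Sigma'=\sqrt2\,\hat\Sigma^{1/2}\hat\nu\hat\Sigma^{1/2}$. By (14) and AM–GM,
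$$\|\Sigma^{-1/2}\hat\Sigma'\Sigma^{-1/2}-\tilde V\|_F\le C\sqrt{\eta(\theta+a)}\le a/2+C'\alpha. \tag{15}$$
Since $\|\tilde V-I\|\lesssim\rho$, we get $\operatorname{err}(\hat\Sigma')\le a/2+C_1\alpha$ for an absolute constant $C_1$.

Repeat this step $\lceil\log_2n\rceil$ times, each time replacing $a$ by $a/2+C_1\alpha$. For small $c$, the bound $a$ stays in the permitted range. The final estimate has $\operatorname{err}(\hat\Sigma)\lesssim\alpha$.

If $\gamma\le c$, we are in this second case. Then (15) and Lemma 7 give $\operatorname{err}_F(\hat\Sigma)\lesssim\alpha+\sqrt{(d^2+t)/n}$. This is $O(\gamma)$, because $\varepsilon^{1/2}(d^2/n)^{1/4}\le\varepsilon+d/\sqrt n$.

### Mean

Return to the original sample $x_i=\mu+\Sigma^{1/2}g_i$. By (F1) and (F2), $(g_i)$ is $(k,O(\alpha))$-stable. With $A=\hat\Sigma^{-1/2}\Sigma^{1/2}$, so is $(Ag_i)$, by (10). That implication is deterministic, so no sample splitting is needed.

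Apply Lemma 6 to the points $\hat\Sigma^{-1/2}y_i$, and return $\hat\mu=\hat\Sigma^{1/2}\hat\nu$. Then
$$\operatorname{err}(\hat\mu)\lesssim\sqrt{\varepsilon\alpha}+\|\bar g\|\lesssim\sqrt{\varepsilon\alpha}+\rho\lesssim\beta .$$

Finally, suppose $\gamma\le c$. The Gaussian relative entropy formula and Pinsker's inequality bound the total variation distance by $O(\operatorname{err}(\hat\mu)+\operatorname{err}_F(\hat\Sigma))=O(\gamma)$. ∎

## 7. Tightness for low-degree tests

We now show that one hard instance matches the middle terms of both $\alpha$ and $\beta$. The method is standard [DKS, MW]. The covariance bound is essentially that of [MW, DHPT], and [DHPT] also give a lower bound of $\tilde\Omega(\varepsilon^2d^2)$ samples for the mean.

**Proposition 8.** *Let $D\ge1$, $\varepsilon\in(0,1/2)$ and $\alpha_D=\varepsilon^{1/2}(d^2/(nD))^{1/4}$. Suppose $320(\varepsilon+\sqrt{d/n})\le\alpha_D\le1$. Then there are numbers*
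$$s=\Theta(\alpha_D),\qquad b=\Theta\big(\varepsilon^{3/4}(d^2/(nD))^{1/8}\big),\qquad\varepsilon'\le\varepsilon/2,$$
*and distributions $P_v=(1-\varepsilon')N(bv,I-svv^\top)+\varepsilon'B_v$, indexed by unit vectors $v$, with the following property. For uniformly random $v$ and every polynomial $f$ of degree at most $D$ in $n$ samples,*
$$\big|\mathbb E_v\mathbb E_{P_v^{\otimes n}}f-\mathbb E_0f\big|\le0.1\sqrt{\operatorname{Var}_0f}.$$
*The subscript $0$ refers to $N(0,I)^{\otimes n}$.*

*Proof.* Put $R^2=\alpha_D/(320\varepsilon)$ and $\kappa=\varepsilon/3$. Let $\xi$ take the values $\kappa R$, $-R$, $2R$ with probabilities proportional to
$$1,\qquad(4\kappa-\kappa^3)/3,\qquad(\kappa-\kappa^3)/6.$$
Direct calculation gives $\mathbb E\xi=\mathbb E\xi^3=0$ and $\Pr(\xi\ne\kappa R)\le\varepsilon/2$. It also gives $s:=\mathbb E\xi^2\in[\varepsilon R^2/3,\varepsilon R^2]$ and $\mathbb E|\xi|^j\le\varepsilon(2R)^j$ for $j\ge1$. Let $P_v$ be the law of $\xi v+(I-svv^\top)^{1/2}g$, with $g$ an independent standard Gaussian vector. Let $b=\kappa R$.

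Put $h_j=\mathbb E(\xi+\mathrm i\sqrt s\,g_0)^j/\sqrt{j!}$, where $g_0\sim N(0,1)$ is independent of $\xi$. Then
$$\mathbb E_{P_v}e^{\langle\lambda,x\rangle-\|\lambda\|^2/2}=\sum_jh_j\langle\lambda,v\rangle^j/\sqrt{j!}.$$
So the orthonormal Hermite polynomial with multi-index $I$, $|I|=j$, has mean $h_j\sqrt{j!/I!}\,v^I$ under $P_v$. We have $h_0=1$ and $h_1=h_2=h_3=0$. For $j\ge4$, using $\mathbb E|g_0|^j\le\sqrt{j!}$,
$$|h_j|\le2^{j-1}(\mathbb E|\xi|^j+s^{j/2})\le\varepsilon(4R)^j.$$
Hence $\phi(u)=\sum_jh_j^2u^j$ is at most $1+2\varepsilon^2(16R^2u)^4$ whenever $0\le16R^2u\le1/2$.

Expand $f$ in the Hermite basis and apply Cauchy–Schwarz. It suffices to prove
$$\sum_{\ell=4}^D\mathbb E\langle v,v'\rangle^\ell\cdot[u^\ell]\phi(u)^n\le0.01,$$
where $v,v'$ are independent uniform unit vectors and $[u^\ell]$ extracts the coefficient of $u^\ell$.

We have $0\le\mathbb E\langle v,v'\rangle^\ell\le(\ell/d)^{\ell/2}$. Also $[u^\ell]\phi^n\le u^{-\ell}\phi(u)^n$ for every $u>0$. Take $u=10\sqrt{\ell/d}$. The hypotheses give
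$$R^4D/d\le320^{-4},\qquad n\varepsilon^2R^8D/d^2=320^{-4}.$$
So $16R^2u\le1/2$ and $\phi(u)^n\le e^\ell$. The sum is at most $\sum_{\ell\ge4}(e/10)^\ell<0.01$. ∎

The hypotheses force $\varepsilon n\ge320^4$. So with probability close to one, a sample from $P_v$ is an $\varepsilon$-corrupted Gaussian sample. An estimator with covariance error below $s/3$, or mean error below $b/2$, would distinguish $P_v$ from $N(0,I)$.

The middle terms of $\alpha$ and $\beta$ thus match the degree-$D$ testing threshold up to factors $O(D^{1/4})$ and $O(D^{1/8})$. When $\alpha_D$ is below the stated range, $\alpha_D$ and $\sqrt{\varepsilon\alpha_D}$ are dominated by the minimax rate $\varepsilon+\sqrt{d/n}$. Like all low-degree bounds, this is evidence of computational optimality, not an unconditional hardness theorem.
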